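\documentclass[12pt]{article}
\usepackage{geometry,amsmath,amsthm,amssymb}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\bG}{\mathbf G}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\SL}{\mathbf{SL}}
\DeclareMathOperator{\ord}{ord}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{$\bG(\OO[t])$ has finiteness length $\operatorname{rank}\bG-1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\OO$ be a ring of $S$-integers in a number field $K$, and let $\bG$ be a simply connected simple group scheme over $\OO$ of $K$-rank $r\geq1$. We prove that $\bG(\OO[t])$ is of type $F_{r-1}$ and that $H^r(\bG(\OO[t]);\QQ)$ is infinite dimensional. The group $\bG$ may be of any type and need not be split. The proof compares the Euclidean building for $\bG(K((t^{-1})))$ with its reductions modulo all primes at once.
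\end{abstract}

\section{Introduction}

By work of Nagao \cite{Nagao} and Krsti\'c--McCool \cite{KM}, $\SL_2(\ZZ[t])$ has no finite generating set and $\SL_3(\ZZ[t])$ has no finite presentation. Bux--Mohammadi--Wortman extended this pattern by showing that $FP_{n-1}$ fails for $\SL_n(\ZZ[t])$ \cite{BMW}. Mohammadi--Wortman conjectured that $FP_r$ fails for the integer polynomial points of every simple group of rank $r$ over a number field \cite{MW}, and Gandini proved their conjecture \cite{Gandini}.

For polynomials over a finite field, the corresponding bound is sharp by the Rank Theorem of Bux--K\"ohl--Witzel \cite{BKW}. Over the integers, the published positive results that we know of concern split groups and degrees $1$ and $2$. Finite generation in rank at least $2$ follows from work on elementary matrices \cite{Suslin,GMV,Stavrova}, and finite presentability has been approached through Steinberg groups and $K_2$ \cite{RS}.

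One can also ask whether the failure of $FP_r$ is visible in cohomology with trivial coefficients, as it virtually is for arithmetic groups over function fields \cite{Wortman}. The main theorem of Cesa--Kelly states that this happens for $\SL_3(\ZZ[t])$ \cite{CK}. Goroff reports a problem in that argument and proves the statement for a subgroup of finite index \cite{Goroff}. We do not use either result.

Our theorem settles both questions, in every rank and every type.

\begin{theorem}\label{main}
Let $\OO$ be a ring of $S$-integers in a number field $K$. Let $\bG$ be a simply connected semisimple group scheme over $\OO$ whose generic fiber is absolutely almost simple of $K$-rank $r\geq1$. Then
\begin{enumerate}
\item $\bG(\OO[t])$ is of type $F_{r-1}$;
\item $H^r(\bG(\OO[t]);\FF)$ is infinite dimensional for every field $\FF$.
\end{enumerate}
In particular, $\bG(\OO[t])$ is of type $F_m$, or of type $FP_m$, exactly when $m<r$.
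\end{theorem}

No primes need to be inverted. For example, $\mathbf{Sp}_{2r}(\ZZ[t])$ has finiteness length $r-1$, and $\mathbf E_8(\ZZ[t])$ is of type $F_7$ but not $FP_8$. If $\bG$ is the spin group of an even unimodular lattice of signature $(q+8k,q)$ with $q,k\geq 1$, then $\bG(\ZZ[t])$ has finiteness length $q-1$. Some hypothesis on the integral model is needed in (1). The kernel of $\SL_n(\ZZ[t])\to\SL_n(\FF_p[t])$ is the group of $\ZZ[t]$-points of another smooth model of $\SL_n$, and its reduction modulo $p^2$ is not finitely generated.

Put $\Gamma=\bG(\OO[t])$ and $z=t^{-1}$, and let $X$ be the Euclidean building for $\bG(K((z)))$. A vertex of $X$ of type $0$ can be reduced modulo each prime of $\OO$, and we define its height by how far these reductions lie from the orbit of the base point. We fill spheres in $X$ in two stages. First we bound the height of a filling disk by pushing it toward chambers at infinity in general position. This adapts the use of random flats by Leuzinger--Young \cite{LY}, and it does not depend on the size of the residue fields. Sets of bounded height are not cocompact, so we then move the disk a bounded number of times through links of vertices, using a sieve to control the new primes which appear. This stage is an arithmetic version of Abramenko's filtration by codistance \cite{Abramenko}. For (2) we build relative cycles from pairs of primes, and pass to group homology by equivariant homology, as in \cite{Wortman,CK}.

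\section{Preliminaries}

A \emph{prime} is a maximal ideal $p$ of $\OO$. We write $\OO_p\subset K$ for the localization, $\ord_p$ for the valuation, and $k_p$ for the residue field. A bar on a matrix or a polynomial denotes reduction modulo $p$. For a finite set of primes $\Sigma$, put $\OO_\Sigma=\bigcap_{p\in\Sigma}\OO_p$.

Fix a closed embedding $\bG\subset\SL_n$ over $\OO$. A minimal $K$-parabolic subgroup extends to a parabolic subgroup scheme $\bP$. Choose a Levi subgroup $\bM$ of $\bP$, and let $\bT$ be its maximal split central torus, which has rank $r$. We use two facts about parabolic subgroups of reductive group schemes \cite[XXVI, \S\S2, 5]{SGA3}. First, the unipotent radical $\bU$ is a vector bundle as a scheme, so $\bU(R)=E\otimes_\OO R$ for a finitely generated projective module $E$. Second, over a semilocal ring, parabolic subgroups of the same type are conjugate.

We refer to \cite{BT,Margaux} for the following description of $X$. It is an $r$-dimensional CAT(0) simplicial complex, on which $\bG(K((z)))$ acts preserving types. The standard apartment is $\mathcal A_0=X_*(\bT)\otimes\mathbb R$. Its origin $x_0$ has stabilizer $\bG(K[[z]])$, and $t^\nu x_0=\nu$ for $\nu\in X_*(\bT)$. Let $\mathcal S_0$ be the dominant sector, which is fixed by $\bP(K[[z]])$, and let $c_0$ be the chamber at its tip. The stabilizer of $c_0$ is the preimage of $\bP(K)$ in $\bG(K[[z]])$. Number the types $0,\dots,r$ so that $x_0$ has type $0$. The \emph{$j$-panel} of a chamber is the face opposite its vertex of type $j$, and $\pi_j$ denotes the $j$-panel of $c_0$.

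For $k=\bar K$ or $k=\bar k_p$, let $X_k$ be the building for the split group $\bG(k((z)))$. It contains a copy of $\mathcal A_0$. There $\mathcal S_0$ lies in a sector $\tilde{\mathcal S}_0$, and $c_0$ lies in the chamber $\tilde c_0$ at its tip. The vertices of $c_0$ lie in pairwise disjoint faces of $\tilde c_0$. Soul\'e's theorem states that $\tilde{\mathcal S}_0$ is a strict fundamental domain for $\bG(k[t])$ acting on $X_k$ \cite{Soule}.

We scale all metrics so that a cocharacter with weights $d_1,\dots,d_n$ in the standard representation has length $(\sum d_i^2)^{1/2}$. If $m$ is the largest order of a pole at $z=0$ of an entry of $g$, then the Cartan decomposition gives
\begin{equation}\label{eq:pole}
m\leq d(x_0,gx_0)\leq nm .
\end{equation}

\subsection{Cell stabilizers}

Call a chamber \emph{generic} if it lies in $\bG(K[t])c_0$. Call a vertex of type $0$ generic if it lies in $\bG(K[t])x_0$. A chamber is generic exactly when its vertex of type $0$ is.

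\begin{lemma}\label{stab}
The stabilizer in $\Gamma$ of a face of a generic chamber is of type $F_\infty$.
\end{lemma}

\begin{proof}
Write the face as $g\sigma$ with $g\in\bG(K[t])$ and $\sigma\subset c_0$. Let $\lambda\in X_*(\bT)$ be a positive multiple of the barycenter of $\sigma$. The stabilizer of $\sigma$ in $\bG(K[t])$ is the group of $K$-points of an algebraic group $\mathbf V\rtimes\mathbf Z$ \cite{Soule,Margaux}. Here $\mathbf Z$ is the centralizer of $\lambda$ in $\bG$, and $\mathbf V$ is a unipotent group of matrices of bounded degree on which $\lambda$ has positive weights. So the stabilizer of $g\sigma$ in $\Gamma$ is commensurable with $\mathbf V(\OO)\rtimes\mathbf Z(\OO)$.

If $S$ contains no finite place, this group is arithmetic and hence of type $F_\infty$ \cite{BS1}. Otherwise choose $\varepsilon\in\OO^\times$ with positive valuation at each finite place of $S$. The normal subgroup $\mathbf V(\OO)\rtimes\langle\lambda(\varepsilon)\rangle$ is trivial or an ascending HNN extension of a finitely generated nilpotent group, so it is of type $F_\infty$. The quotient $\mathbf Z(\OO)/\langle\lambda(\varepsilon)\rangle$ is of type $F_\infty$ because $S$-arithmetic subgroups of reductive groups are \cite{BS2}.
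\end{proof}

\subsection{Links}\label{links}

Let $\sigma$ be a face of $c_0$ with barycenter $\lambda$, and choose $m\geq1$ with $m\lambda\in X_*(\bT)$. Let $\bL_\sigma\leq\bG$ be the identity component of the centralizer of $(m\lambda)(\mu_m)$. This is a reductive group scheme over $\OO$, and its roots are the $\alpha$ with $\alpha(\lambda)\in\ZZ$. We always regard $\bL_\sigma(R)$ as a subgroup of $\bG(R[t,z])$ through $l\mapsto t^\lambda lt^{-\lambda}$.

The link of $\sigma$ is the spherical building for $\bL_\sigma(K)$. The chamber $c_0$ corresponds to the parabolic subgroup scheme $\bQ_\sigma=\bM\bU_\sigma$ whose roots satisfy $\alpha\geq\alpha(\lambda)$ on $c_0$. Let $\bQ_\sigma^-=\bM\bU_\sigma^-$ be the opposite one. Its roots satisfy $0=\alpha(x_0)\leq\alpha(\lambda)$, so
\begin{equation}\label{eq:neg}
\bU_\sigma^-(R)\leq\bG(R[t]).
\end{equation}
For $\sigma=x_0$ we have $\bL_\sigma=\bG$ and $\bQ_\sigma=\bP$.

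Thus the chambers containing a given simplex of $X$ are the $K$-points of a flag variety, and they carry a $p$-adic topology for each $p$. Since $\bL_\sigma/\bQ_\sigma$ is projective, its $K$-points extend over $\OO_\Sigma$. Hence $\bL_\sigma(\OO_\Sigma)$ is transitive on the chambers containing $\sigma$. By following a gallery, we can write every chamber of $X$ as $l_1\cdots l_kc_0$, with each $l_i$ in one of the groups $\bL_{\pi_j}(\OO_\Sigma)$. In particular, $\bG(\OO_\Sigma[t,z])$ is transitive on chambers.

\subsection{Apartments in general position}

If $e$ and $d$ are opposite chambers of a spherical building, let $A(e,d)$ be the apartment containing them.

\begin{lemma}\label{cone}
Suppose that $e$ is opposite each of $d_1,\dots,d_m$ in a spherical building of dimension $r-1$. Then $\bigcup_iA(e,d_i)$ is $(r-2)$-connected.
\end{lemma}

\begin{proof}
Contract the $(r-2)$-skeleton along the unique geodesics to an interior point of $e$. These geodesics stay in the given apartments.
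\end{proof}

We need formulas for such apartments. Fix a face $\sigma$ of $c_0$ and drop it from the notation. Over an algebraically closed field, a nonempty open subset of $\bL$ which is invariant under $\bQ^-$ on one side must meet $\bU$. It follows that every point of $\bL/\bQ$ is moved into the open cell $\bU^-\bQ/\bQ$ by some element of $\bU$. That is,
\begin{equation}\label{eq:gauss}
\bL(k)=\bU(k)\,\bU^-(k)\,\bQ(k)\qquad\text{for $k$ algebraically closed.}
\end{equation}

Now let $\sigma$ be a vertex. The chambers of $\mathcal A_0$ containing $\sigma$ give finitely many $\OO$-points $\xi_w$ of $\bL/\bQ$, all fixed by $\bM$. Consider the open subscheme of $\bL$ consisting of the products $x=uq$, with $u\in\bU$ and $q\in\bQ^-$, such that every $u\xi_w$ lies in the open cell. It meets every fiber. It is defined by the nonvanishing of determinants in the adjoint representation, and since the class group of $\OO$ is finite, it is the nonvanishing locus of one function $\Delta\in\OO[\bL]$. On this subscheme, define $\phi_w(x)\in\bU^-$ by $\phi_w(x)\bQ=u\xi_w$.

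Suppose that $\Delta(l^{-1}e)\neq0$, where $l$ and $e$ are points of $\bL$ over $K$ or $K((z))$. Then the chambers $e\bQ^-$ and $l\bQ$ are opposite, and the chambers of their apartment are the $l\phi_w(l^{-1}e)\bQ$.

\begin{lemma}\label{general}
For each $a$ there is an $a'$ with the following property. Let $p$ be any prime, and let $(F,A,\ord)$ be either $(K,\OO_p,\ord_p)$ or $(\bar k_p((z)),k_p[z],\ord_z)$. Let $l_1,\dots,l_m\in\bL(F)$ with $m\leq a$. Let $f_1,\dots,f_m$ be polynomials over $F$ in the matrix entries, of degree at most $a$. Suppose that all entries of the $l_i$ and all coefficients of the $f_i$ have order at least $-a$, and that $\ord f_i(l_i)\leq a$. Then there is an $e\in\bU(A)$ such that, for all $i$ and $w$,
\[
\ord\Delta(l_i^{-1}e)\leq a'\qquad\text{and}\qquad\ord f_i\big(l_i\phi_w(l_i^{-1}e)\big)\leq a'.
\]
If the entries and coefficients have nonnegative order, $\ord f_i(l_i)=0$, and $p$ lies outside a finite set depending only on $a$, then $a'$ can be replaced by $0$.
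\end{lemma}

\begin{proof}
First let $F^*$ be any field over $\OO$, let $A^*\subset F^*$ be an infinite $\OO$-subalgebra, and suppose that we have data over $F^*$ with $f_i(l_i)\neq0$. The image of $\phi_w$ is invariant under conjugation by $\bT$, and a cocharacter of $\bT$ contracts $\bU^-$ to $1$. So $1$ lies in the closure of the image, and $f_i(l_i\phi_w(x))$ is a nonzero rational function of $x$. Therefore the set of $e\in\bL$ at which all the displayed functions are nonzero is open and nonempty. It is right $\bQ^-$-invariant, so it meets $\bU$. It then meets the Zariski dense subset $\bU(A^*)$.

Suppose now that for each $N$ there is a counterexample with $a'=N$, over a triple $(F_N,A_N,\ord)$. Fix a nonprincipal ultrafilter. Let $F^*$ be the ring of sequences in $\prod F_N$ whose orders do not tend to $-\infty$ along the ultrafilter, modulo the ideal of sequences whose orders tend to $+\infty$. This is a field. The image $A^*$ of $\prod A_N$ is infinite, as it contains an element of order $1$. The counterexamples define data over $F^*$ with $f_i(l_i)\neq0$. Choose $e\in\bU(A^*)$ as above and lift it to a sequence $e_N\in\bU(A_N)$. The orders in the lemma are then bounded along the ultrafilter, which is a contradiction.

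For the last assertion, suppose that there are counterexamples at infinitely many primes. Use the same argument with $F^*$ the ultraproduct of the residue fields of $\ord$, and $A^*$ the ultraproduct of the fields $k_p$.
\end{proof}

\subsection{The height function}\label{height}

Write a chamber as $c=gc_0$, and its vertex of type $0$ as $x=gx_0$, with $g\in\bG(\OO_p[t,z])$. By the description of the stabilizers of $x_0$ and $c_0$, the \emph{reductions} $\bar x=\bar gx_0$ and $\bar c=\bar gc_0$ in $X_{\bar k_p}$ do not depend on $g$. On the chambers of a link, $c\mapsto\bar c$ is $p$-adically locally constant.

On $X_k$, let $h$ be the distance to the orbit $\bG(k[t])x_0$. By Soul\'e's theorem, each element of $\bG(k((z)))$ can be written as
\begin{equation}\label{eq:birk}
g=\gamma\,t^\mu\beta,\qquad\gamma\in\bG(k[t]),\quad\beta\in\bG(k[[z]]),
\end{equation}
and then $h(gx_0)=|\mu|$. Using the Weyl group, we will take $\mu$ to be antidominant. The weights $d_i$ of $\mu$ are the degrees in the splitting of the vector bundle on $\mathbb P^1_k$ obtained by gluing $k[t]^n$ to $gk[[z]]^n$.

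For a vertex $x\in X$ of type $0$, put $h_p(x)=h(\bar x)$, and let $h_0(x)$ be the value of $h$ at $x\in X_{\bar K}$. The splitting type of a special fiber majorizes that of the generic fiber, and the two agree for almost all $p$. So $h_p(x)\geq h_0(x)$, with equality for almost all $p$. By \eqref{eq:pole}, each $h_p$ is $n$-Lipschitz. Define the \emph{height} of $x$ to be
\[
H(x)=\max\big\{2h_0(x),\ \max_ph_p(x)\big\}.
\]
We extend $H$ to a $\Gamma$-invariant $2n$-Lipschitz function on $X$ by $H(y)=\inf_x\big(H(x)+2n\,d(x,y)\big)$.

The vertex $x$ is generic exactly when $h_0(x)=0$. Indeed, if $h_0(x)=0$ then there is a unique $\gamma\in\bG(\bar K[t])$ with $\gamma x_0=x$ and $\gamma|_{t=0}=1$, and uniqueness forces $\gamma$ to be defined over $K$.

\subsection{The defect}

Cocompactness is governed by a finer invariant. For an $\OO$-algebra $R$ and $g\in\bG(R[t,z])$, put
\[
\mathcal H(g)=R[t,z]^n\big/\big(tR[t]^n+gR[z]^n\big).
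\]
This is $H^1(\mathbb P^1_R,\mathcal E(-1))$ for the vector bundle $\mathcal E$ defined by $g$. Over $k=\bar K$ or $\bar k_p$ it vanishes exactly when $h(gx_0)=0$. For $x=gx_0$ with $g\in\bG(\OO_p[t,z])$, define the \emph{defect} $\delta_p(x)$ to be the length of the $\OO_p$-module $\mathcal H(g)$. The defect is $\bG(\OO_p[t])$-invariant. It is finite exactly when $x$ is generic, and in that case it is zero for almost all $p$.

We say that a matrix $y$ has \emph{span} at most $b$ if the entries of $y^{\pm1}$ involve only $t^{-b},\dots,t^b$.

\begin{lemma}\label{poly}
Let $R$ be $\OO$ or $\OO_p$, let $g\in\bG(R[t,z])$, and let $b\geq1$. There is a finite set $\Phi$ of homogeneous polynomials over $R$, of degree at most $2bn$ in the coefficients of a matrix $y$ of span at most $b$, with the following properties.
\begin{enumerate}
\item If $k$ is a field over $R$ and $y\in\bG(k[t,z])$, then $\mathcal H(gy)=0$ exactly when $f(y)\neq0$ for some $f\in\Phi$.
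\item If $y\in\bG(K[t,z])$, $0\neq s\in\OO_p$, and $sy$ has coefficients in $\OO_p$, then $\delta_p(gyx_0)\leq\min_{f\in\Phi}\ord_pf(sy)$. Equality holds if $s=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The module $M=R[t,z]^n/(g^{-1}tR[t]^n+z^bR[z]^n)$ is finitely presented. For $y$ over any $R$-algebra, $\mathcal H(gy)$ is the base change of $M$ modulo the columns of the matrices $z^iy$ with $0\leq i<2b$. Append these columns to a presentation matrix of $M$, and let $\Phi$ be the set of maximal minors. This proves (1) and the case $s=1$ of (2).

In general, write $yx_0=y'x_0$ with $y'\in\bG(\OO_p[t,z])$. The module $y'\OO_p[z]^n=\OO_p[t,z]^n\cap yK[[z]]^n$ contains $z^b\OO_p[z]^n$ and the columns of $sy$. So $\mathcal H(gy')$ is a quotient of the module whose Fitting ideal is generated by the $f(sy)$.
\end{proof}

A \emph{divisor} is a family $a=(a_p)$ of nonnegative integers, almost all zero. Let $Z_a$ be the union of the chambers whose vertex of type $0$ satisfies $\delta_p\leq a_p$ for all $p$. These $\Gamma$-invariant subcomplexes exhaust the union of the generic chambers.

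\begin{lemma}\label{cocompact}
If $\gamma\in\bG(K[t])$ and $\gamma|_{t=0}=1$, then every coefficient of $\gamma$ has $\ord_p\geq-\delta_p(\gamma x_0)$. The group $\Gamma$ acts cocompactly on each $Z_a$.
\end{lemma}

\begin{proof}
Let $R=\OO_p$, with uniformizer $\varpi$. Write $\gamma x_0=gx_0$ with $g\in\bG(R[t,z])$, and suppose that $\delta_p(\gamma x_0)\leq m$. Then $\varpi^m$ kills $\mathcal H(g)$. So for each standard basis vector $e_i$, some element of $R[t]^n\cap gR[z]^n$ takes the value $\varpi^me_i$ at $t=0$. This element lies in $K[t]^n\cap\gamma K[z]^n=\gamma K^n$, so it equals $\varpi^m\gamma e_i$. This proves the first claim, and shows that
\[
\varpi^mR[t]^n\subset\gamma^{-1}R[t]^n\subset\varpi^{-mn}R[t]^n.
\]
The special fiber of $\mathcal E$ has all $d_i\geq-m$, so $\mathcal E(m)$ is generated by its global sections $R[t]^n\cap t^mgR[z]^n$. Hence the $R[t]$-module $\gamma^{-1}R[t]^n$ is generated by vectors of degree at most $m$. This leaves finitely many possibilities for it, and only one if $m=0$.

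Therefore the vertices $\gamma x_0$ of $Z_a$ give finitely many modules $\gamma^{-1}\OO[t]^n$, and this module determines the coset $\Gamma\gamma$. Finally, the stabilizer of $\gamma x_0$ is $S$-arithmetic in $\gamma\bG(K)\gamma^{-1}$, so it has finitely many orbits of minimal parabolic subgroups \cite{Borel}.
\end{proof}

\section{Construction of an $(r-2)$-connected $\Gamma$-complex}

The aim of this section is the following proposition. From now on, a \emph{sphere} is a map from $S^i$ with $0\leq i\leq r-2$.

\begin{proposition}\label{connected}
For each divisor $a$ there is a divisor $a'\geq a$ such that every sphere in $Z_a$ is null-homotopic in $Z_{a'}$.
\end{proposition}

\subsection{Disks of bounded height}

\begin{lemma}\label{push}
For each $D>0$ there are $L$ and $b_0$ with the following property. For every finite subcomplex $F\subset X^{(r-1)}$ there is a continuous map $\eta:F\to\partial X$ such that, whenever $H(x)\geq b_0$, the point at distance $L$ along the ray from $x$ to $\eta(x)$ has height at most $H(x)-D$.
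\end{lemma}

\begin{proof}
In this proof $\bL=\bG$ and $\bQ=\bP$. The word ``bounded'' and the constants $C$ refer to bounds which depend only on $\bG\subset\SL_n$.

For each vertex $v$ of $F$, choose a vertex $x_v$ of type $0$ in a common chamber with $v$. Let $\Sigma$ consist of the primes $p$ with $h_p(x_v)\neq h_0(x_v)$ for some $v$, together with one further prime $p^*$. Put $R=\OO_\Sigma$, and write $x_v=g_vx_0$ with $g_v\in\bG(R[t,z])$. For each $p\in\Sigma$, apply \eqref{eq:birk} to $\bar g_v$ to obtain $\mu_{v,p}$ and $\beta_{v,p}$. Let $\Theta\in\OO[\bG]$ have nonvanishing locus $\bU^-\bP$.

Say that $y\in\bG(K(z))$ has \emph{size} at most $a$ if there is an $s\in R[z]$ such that $sy$ has entries in $R[z]$ and $\ord_z\bar s\leq a$ for all $p\in\Sigma$. Such a $y$ has a reduction $\bar y\in\bG(k_p(z))$ for each $p\in\Sigma$. Products and inverses of elements of bounded size have bounded size. A chamber of $\partial X$ is \emph{$a$-good for $v$} if it equals $g_vy\bP$, where $y$ has size at most $a$ and
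\[
\ord_z\Theta(\beta_{v,p}\,\bar y)\leq a\qquad\text{for all }p\in\Sigma.
\]

\emph{Step 1: choosing the directions.} To each simplex $\sigma$ of $F$ we assign a set $E(\sigma)$ of boundedly many chambers of $\partial X$. Each of them will be $a$-good for some vertex of $\sigma$, with $a$ bounded. Their union will be $(r-2)$-connected, and $E(\tau)\subset E(\sigma)$ when $\tau\subset\sigma$.

Let $\sigma=v$ be a vertex. The polynomial $u\mapsto\Theta(\beta_{v,p}u)$ on $\bU^-$ has bounded degree. It is nonzero modulo $z$, because $\bU^-\bP$ is dense. By Lagrange interpolation it has bounded order at some point whose coordinates are bounded powers of $z$. Use the Chinese remainder theorem to lift these points, one for each $p\in\Sigma$, to a single $y\in\bU^-(R[z])$. Put $E(v)=\{g_vy\bP\}$.

Now let $\dim\sigma>0$, and let $g_{v_i}y_i\bP$ be the chambers already assigned to its proper faces. Fix a vertex $v$ of $\sigma$. By \eqref{eq:pole}, the elements $l_i=g_v^{-1}g_{v_i}y_i$ have bounded size. For each $p\in\Sigma$, apply Lemma \ref{general} over $\bar k_p((z))$ to the elements $\bar l_i$ and the polynomials
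\[
f_i(x)=\Theta\big(\beta_{v_i,p}\,\bar g_{v_i}^{-1}\bar g_v\,x\big).
\]
Lift the resulting points to a single $e\in\bU(R[z])$. The entries of $\phi_w$ are polynomials in the matrix entries and $\Delta^{-1}$. So the bound on $\Delta$ shows that $y_i\phi_w(l_i^{-1}e)$ has bounded size. The bound on $f_i$ then shows that the chamber $g_{v_i}y_i\phi_w(l_i^{-1}e)\bP$ is $a$-good for $v_i$, with $a$ bounded. Let $E(\sigma)$ consist of these chambers. They form the apartments joining $g_ve\bP^-$ to the earlier chambers, so Lemma \ref{cone} applies.

Since $\dim F\leq r-1$, we can now define $\eta$ by induction over the skeleta, sending each $\sigma$ into the union of $E(\sigma)$.

\emph{Step 2: estimating the height.} Let $x\in F$, and suppose that $\eta(x)$ lies in the good chamber $g_vy\bP$, where $v$ is a vertex of a simplex containing $x$. The tip of the sector $g_vy\mathcal S_0$ is a bounded distance from $x$. So the point at distance $L$ from $x$ toward $\eta(x)$ is a bounded distance from a vertex
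\[
x'=g_vy\,t^\nu x_0,\qquad\nu\in X_*(\bT)\cap\mathcal S_0,\qquad\big||\nu|-L\big|\leq C.
\]
Write $x'=g'x_0$ with $g'\in\bG(R[t,z])$. The matrix $sg'^{-1}g_vyt^\nu$ has entries in $R[t,z]\cap K[[z]]=R[z]$. For $p\in\Sigma$, it follows from \eqref{eq:pole} that the reduction of $x'$ is a bounded distance from $\bar g_v\bar yt^\nu x_0$.

Put $\mu=\mu_{v,p}$, and factor $\beta_{v,p}\bar y=uq$ with $u\in\bU^-$ and $q\in\bP$. By the bound on $\Theta$, the entries of $q$ have poles of bounded order. The same is true of $t^{-\nu}qt^\nu$, because $\nu$ is dominant. Therefore
\[
h_p(x')\leq h(t^\mu ut^\nu x_0)+C.
\]
We can write $t^\mu ut^{-\mu}=u_1u_2$ with $u_1\in\bU^-(\bar k_p[t])$ and $u_2\in\bU^-(\bar k_p[[z]])$. Since $u_1$ preserves $h$ and $u_2$ fixes $x_0$, we obtain
\[
h_p(x')\leq|\mu+\nu|+C.
\]
The absolute root system is irreducible, $\mu$ is antidominant, and $\nu$ is dominant. So $\langle\mu,\nu\rangle\leq-\epsilon|\mu||\nu|$, where $\epsilon>0$ depends only on the root system. Since $|\mu|=h_p(x_v)$, considering the cases $|\mu|\geq L^2$ and $|\mu|<L^2$ gives, for $L\geq1$,
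\[
h_p(x')\leq\max\{h_p(x_v)-\epsilon L,\ L^2+L\}+C\qquad(p\in\Sigma).
\]
The same inequality holds for $h_0$, because $h_0(x')\leq h_{p^*}(x')$ and $h_{p^*}(x_v)=h_0(x_v)$. For $p\notin\Sigma$, the Lipschitz bound gives
\[
h_p(x')\leq h_0(x_v)+n(L+C)\leq\tfrac12H(x_v)+n(L+C).
\]
The lemma follows by choosing first $L$ and then $b_0$ sufficiently large.
\end{proof}

\begin{lemma}\label{bounded}
For each $b$ there is a $b'$ such that every sphere in $\{H\leq b\}$ is null-homotopic in $\{H\leq b'\}$.
\end{lemma}

\begin{proof}
Let $D-1$ bound the variation of $H$ on a chamber, and take $L$ and $b_0$ from Lemma \ref{push}. After increasing $b$, we may assume that $b\geq b_0$ and that the sphere is cellular. It bounds a disk in a finite subcomplex $F\subset X^{(r-1)}$. Move each $x\in F$ toward $\eta(x)$ by the distance $\min\{L,\max\{0,H(x)-b\}\}$. Then return the disk to $X^{(r-1)}$ by cellular approximation, moving each point within a chamber.

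This does not move the sphere. Points of height at least $b+L$ lose at least $1$ in height, and all other points end with height at most $b'=b+L+2nL+D$. After finitely many repetitions, the disk lies in $\{H\leq b'\}$.
\end{proof}

\subsection{Moving disks through links}

A \emph{system} is a collection of sets of chambers of $X$ which is directed under inclusion. For a set of chambers $C$, let $|C|$ be their union, and let $|C|_j$ be the union of their $j$-panels. Call a system \emph{$j$-flexible} if for each member $C$ and each $m$ there is a member $C'$ with the following property. Whenever $d_1,\dots,d_m\in C$ share a vertex of type $j$, there is a chamber $e$ opposite to all of them in the link of this vertex, such that all chambers of the apartments $A(e,d_i)$ belong to $C'$.

\begin{lemma}\label{transfer}
Let $\mathfrak C$ and $\mathfrak D$ be $j$-flexible systems. Suppose that each member of $\mathfrak C$ lies in a member of $\mathfrak D$, and that for each $D\in\mathfrak D$ there is a $C\in\mathfrak C$ with $|D|_j\subset|C|$. Then for all $C\in\mathfrak C$ and $D\in\mathfrak D$ there is a $C'\in\mathfrak C$ such that every sphere in $|C|\cap|D|$ which is null-homotopic in $|D|$ is null-homotopic in $|C'|$.
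\end{lemma}

\begin{proof}
We claim that for each member $C$ of a $j$-flexible system there are a member $C_1\supset C$ and a map $\psi:|C|^{(r-1)}\to|C_1|_j$ which fixes $|C|_j$ and is homotopic in $|C_1|$ to the inclusion.

Let $v$ be a vertex of $|C|$ of type $j$. For each simplex $\sigma\ni v$ of $|C|^{(r-1)}$, we choose a set $E(\sigma)$ of chambers containing $v$, by induction on dimension. Take one chamber of $C$ containing $\sigma$, together with the sets $E(\tau)$ for the proper faces $\tau\ni v$ of $\sigma$. Let $E(\sigma)$ consist of the chambers of the apartments which flexibility provides for these. The cardinality of $E(\sigma)$ is bounded in terms of $\dim\sigma$, so all the sets $E(\sigma)$ lie in one member $C_1$. By Lemma \ref{cone}, we can extend the identity of $|C|_j$ so that each $\sigma$ is sent into $|E(\sigma)|_j$. The homotopy exists because the star of $v$ in $|C_1|$ is a cone.

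Now use the claim for $C$ to homotope the sphere into $|C_1|_j$. The new sphere bounds a disk in $|D_1|^{(r-1)}$, where $D_1\in\mathfrak D$ contains $D\cup C_1$. The claim for $D_1$ moves this disk into some $|D_2|_j$ without changing its boundary. Choose $C'\supset C_1$ with $|D_2|_j\subset|C'|$.
\end{proof}

\subsection{Lowering the defect}

Let $j_1,j_2,\dots$ be the periodic sequence $0,1,\dots,r,0,1,\dots$. For a chamber $c$, let $\delta_p^0(c)$ be the defect of its vertex of type $0$, and put
\[
\delta_p^k(c)=\min\{\delta_p^{k-1}(c')\mid c'\text{ has the same $j_k$-panel as }c\}.
\]
These functions are $\bG(\OO_p[t])$-invariant and nonincreasing in $k$. For $g\in\bG(K[t,z])$ we have
\begin{equation}\label{eq:delta}
\delta_p^k(gc_0)=\min\{\delta_p(g\,l_k\cdots l_1x_0)\mid l_i\in\bL_{\pi_{j_i}}(\OO_p)\}.
\end{equation}
By Lemma \ref{poly}, applied in the charts $l\,\bU^-_\sigma$, the condition $\delta_p^k\leq m$ is $p$-adically open on each link. Whether $\delta_p^k(c)$ is finite does not depend on $p$. Define
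\begin{align*}
C_k(a)&=\{c\mid c\text{ is generic and }\delta_p^k(c)\leq a_p\text{ for all }p\},\\
D_k(b)&=\{c\mid H\leq b\text{ on }c\text{ and }\delta_p^k(c)<\infty\}.
\end{align*}
As $a$ and $b$ vary, these sets form systems $\mathfrak C_k$ and $\mathfrak D_k$. Note that $|C_0(a)|=Z_a$.

\begin{lemma}\label{start}
For each $b$ there are $k$ and a divisor $a$ such that every chamber on which $H\leq b$ satisfies $\delta_p^k\leq a_p$ for all $p$.
\end{lemma}

\begin{proof}
Write the chamber as $gc_0$ with $g\in\bG(\OO_p[t,z])$. In $X_{\bar k_p}$, a gallery whose length is bounded in terms of $b$ joins $\bar g\tilde c_0$ to a chamber with a vertex in $\bG(\bar k_p[t])x_0$. Each chamber of this gallery contains a translate of $c_0$. Consecutive translates differ in at most one vertex, since the vertices of $c_0$ lie in disjoint faces of $\tilde c_0$. After inserting repetitions and using \eqref{eq:gauss}, we obtain a $k$ depending only on $b$ such that
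\[
h(\bar g\,u_ku_k'\cdots u_1u_1'x_0)=0\quad\text{for some }u_i\in\bU_{\pi_{j_i}}(\bar k_p),\ u_i'\in\bU^-_{\pi_{j_i}}(\bar k_p).
\]
By Lemma \ref{poly}(1), one of the polynomials $f(u_ku_k'\cdots u_1u_1')$ is nonzero modulo $p$. It is defined on an affine space over $\OO_p$, and its degree and number of variables are bounded in terms of $k$. By interpolation, it has order at most $a_p$ at some $\OO_p$-point. Here $a_p$ depends only on $k$ and $p$, and is $0$ once $|k_p|$ exceeds the degree. Now apply Lemma \ref{poly}(2).
\end{proof}

\begin{lemma}\label{panels}
Let $k\geq1$ and $j=j_k$. Then $|C_k(a)|_j\subset|C_{k-1}(a)|$, and $|D_k(b)|_j\subset|D_{k-1}(b')|$ for some $b'$ depending only on $b$.
\end{lemma}

\begin{proof}
The second claim holds because $H$ is Lipschitz. For the first, let $gc_0\in C_k(a)$ with $g\in\bG(K[t])$. By \eqref{eq:neg}, the chambers $guc_0$ with $u\in\bU^-_{\pi_j}(K)$ are generic. They are $p$-adically dense among the chambers containing $g\pi_j$. So for each $p$, the inequality $\delta_p^{k-1}(guc_0)\leq a_p$ holds on a nonempty $p$-adically open set of $u$. By the Chinese remainder theorem, we can choose $u$ in these sets for the finitely many $p$ at which $g$ is not integral, and integral at all other primes. At the other primes $\delta_p^0(guc_0)=0$.
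\end{proof}

It remains to verify flexibility. We do this at one prime first.

\begin{lemma}\label{local}
Given $k$, $m$, $p$ and $a_p$, there is an $a_p'$ with the following property. Let $d_1,\dots,d_m$ be chambers with a common vertex $v$ and with $\delta_p^k(d_i)\leq a_p$. Then some chamber $e$ is opposite to all of them in the link of $v$, and $\delta_p^k\leq a'_p$ on the apartments $A(e,d_i)$. If $a_p=0$ and $p$ lies outside a finite set depending only on $k$ and $m$, we can take $a'_p=0$.
\end{lemma}

\begin{proof}
Write $v=g\sigma$, with $g\in\bG(\OO_p[t,z])$ and $\sigma$ a vertex of $c_0$. Write $d_i=gl_ic_0$ with $l_i\in\bL_\sigma(\OO_p)$. By \eqref{eq:delta}, we have $\delta_p(gl_iy_ix_0)\leq a_p$, where $y_i$ is a product of the form appearing there. The span of $ly_i$, for $l\in\bL_\sigma$, is bounded in terms of $k$. So Lemma \ref{poly} gives homogeneous polynomials $f_i(l)=f(ly_i)$ over $\OO_p$, of degree bounded in terms of $k$, with $\ord_pf_i(l_i)\leq a_p$.

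Apply Lemma \ref{general} over $K$. The chambers of the resulting apartments are the $gl_{i,w}c_0$, where $l_{i,w}=l_i\phi_w(l_i^{-1}e)$. The bound on $\Delta$ provides an $s$ of bounded order such that $sl_{i,w}$ is integral at $p$. By Lemma \ref{poly}(2),
\[
\delta_p^k(gl_{i,w}c_0)\leq\delta_p(gl_{i,w}y_ix_0)\leq\deg(f_i)\ord_ps+\ord_pf_i(l_{i,w}).
\]
The right side is bounded, and it is $0$ in the situation of the last assertion of Lemma \ref{general}.
\end{proof}

\begin{lemma}\label{flexible}
The systems $\mathfrak D_k$ for $k\geq0$, and $\mathfrak C_k$ for $k\geq1$, are $j$-flexible for every $j$. The system $\mathfrak C_0$ is $0$-flexible.
\end{lemma}

\begin{proof}
For $\mathfrak D_k$, use Lemma \ref{local} at any one prime, and the fact that $H$ is Lipschitz. For $\mathfrak C_0$, any common opposite chamber will do, since $\delta_p^0$ is constant on the link of a vertex of type $0$.

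Let $k\geq1$, and let $d_1,\dots,d_m\in C_k(a)$ share a vertex $v$. Let $a'$ be the divisor provided by Lemma \ref{local}. In the flag variety $\mathcal F$ of the link of $v$, the points opposite to $d_1$ form an affine space $\mathbb A$ over $K$. Let $W\subset\mathbb A$ be the open set of points opposite to every $d_i$. For each $p$, let $V_p$ be the set of $e\in W(K)$ such that $\delta_p^k\leq a'_p$ on every $A(e,d_i)$. At one sufficiently large prime we require instead that $\delta_p^0=0$, which forces these apartments to consist of generic chambers. By Lemma \ref{local}, every $V_p$ is nonempty and $p$-adically open. We must show that $\bigcap_pV_p\neq\emptyset$.

\medskip\noindent\emph{Claim.} There is a closed $K$-subvariety $Y\subset\mathbb A$ of codimension at least $2$ such that, for almost all $p$, the set $V_p$ contains every $p$-integral point of $W(K)$ whose reduction is not in the reduction of $Y$.
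\medskip

It suffices to treat one $d_i$ at a time. An element of $\bG(K[t])$ is integral at almost all primes, so we may assume that $d_i=c_0$ and $\mathcal F=\bL_v/\bQ_v$. Let $\mathcal F^1\subset\mathcal F$ be the set of points $l\bQ_v$ such that $h(lyx_0)=0$ for some $y\in\bL_{\pi_0}(\bar K)$. Reductive groups over $K$ are unirational, so $\bL_{\pi_0}(K)$ is Zariski dense. By Lemma \ref{poly} with $g=1$, the preimage of $\mathcal F^1$ in $\bL_v$ is therefore the union of the nonvanishing loci of finitely many functions $f(ly)$, with $y\in\bL_{\pi_0}(K)$. Thus $\mathcal F^1$ is an open $K$-subvariety. Moreover, if we fix a model of $\mathcal F^1$, then for almost all $p$ its $\OO_p$-points are chambers with $\delta_p^1=0$.

We now work over $\bar K$. Let $B\leq\bQ_v$ be the Borel subgroup of $\bL_v$ which fixes $\tilde c_0$, and let $B^-$ be its opposite in the standard apartment. As in \eqref{eq:neg}, we have $B^-\leq\bG(\bar K[t])$, so $\mathcal F^1$ is $B^-$-invariant. The $B^-$-orbits of codimension at most $1$ in $\mathcal F$ are among those of $c_0$ and $sc_0$, where $s$ is the reflection in a wall of $\tilde c_0$ through $v$. Such a wall contains either $x_0$ or $\pi_0$, and in both cases $sc_0\in\mathcal F^1$. So $\mathcal F-\mathcal F^1$ is a union of $B^-$-orbits of codimension at least $2$. Orbits of $B$ and $B^-$ are transverse, since their Lie algebras span that of $\bL_v$. Hence $\mathcal F-\mathcal F^1$ meets every $B$-orbit in codimension at least $2$.

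Each chamber of $A(e,c_0)$ is given by a $B$-equivariant rational map $\rho:\mathcal F\dashrightarrow\mathcal F$ of $e$, defined over $K$. Since $\mathcal F$ is smooth and projective, $\rho$ is regular outside a $B$-invariant set of codimension at least $2$. It maps each $B$-orbit in its domain onto a $B$-orbit, with fibers of constant dimension. It follows that $\rho$ restricts to a morphism $\mathbb A-Y\to\mathcal F^1$, for some $Y$ of codimension at least $2$. This morphism extends to the models after finitely many primes are inverted. Taking the union of the finitely many sets $Y$ proves the claim, since $\delta_p^k\leq\delta_p^1$.

We finish with the standard argument for strong approximation off codimension $2$; see, for example, \cite{CX}. Choose $e_0\in W(K)-Y$. By the claim, $e_0\in V_p$ for all $p$ outside a finite set $\Sigma$. The cone over $Y$ with vertex $e_0$ lies in a proper subvariety of $\mathbb A$. By weak approximation, there is a point $e_1\neq e_0$ outside this subvariety which lies in $V_p$ for all $p\in\Sigma$.

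The line $e(\lambda)=e_0+\lambda(e_1-e_0)$ meets every $V_p$. It misses $Y$, and so it misses $Y$ modulo all primes outside a finite set $\Sigma'$. Enlarge $\Sigma'$ to contain the exceptions to the claim. By the Chinese remainder theorem, infinitely many $\lambda\in K$ are integral outside $\Sigma'$ and satisfy $e(\lambda)\in V_p$ for $p\in\Sigma'$. For all but finitely many of them $e(\lambda)\in W$, and then $e(\lambda)$ lies in every $V_p$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{connected}]
By Lemma \ref{cocompact}, $H$ is bounded on $Z_a$, so $C_0(a)$ lies in a member of $\mathfrak D_0$. By Lemmas \ref{bounded} and \ref{start}, there are $k$ and $b$ such that every sphere in $Z_a$ is null-homotopic in $|D_k(b)|$.

Lemmas \ref{panels} and \ref{flexible} allow us to apply Lemma \ref{transfer} to $\mathfrak D_{i-1}$ and $\mathfrak D_i$, with $j=j_i$, for $i=k,\dots,1$. So every sphere in $Z_a$ is null-homotopic in $|D_0(b')|$, for some fixed $b'$.

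By Lemma \ref{start}, $D_0(b')$ lies in a member of $\mathfrak C_{k'}$ for some $k'$. Apply Lemma \ref{transfer} to $\mathfrak C_{i-1}$ and $\mathfrak C_i$ for $i=k',\dots,1$. The last application is permitted because $j_1=0$. We conclude that every sphere in $Z_a$ is null-homotopic in $|C_0(a')|=Z_{a'}$, for some fixed $a'$.
\end{proof}

\section{Cycles in $\Gamma\backslash X$}

Orient the chambers of $X$ by the order of the types. For a field $\FF$, the space of coinvariants $C_r(X,Z_a;\FF)_\Gamma$ of the relative cellular chains has a basis indexed by the $\Gamma$-orbits of chambers which are not in $Z_a$.

\begin{proposition}\label{cycles}
There are a divisor $a$ and, for almost every prime $p$, an $r$-chain $B_p$ in $X$ with boundary in $Z_a$, such that the images of the $B_p$ in $C_r(X,Z_a;\FF)_\Gamma$ are linearly independent.
\end{proposition}

Each $B_p$ will be the cone on an apartment in the link of a vertex. The varying prime $p$ distinguishes these vertices. A fixed prime $q$ prevents cancellation among the chambers of one cone.

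\begin{lemma}\label{apartment}
Fix a prime $q$. There are a generic vertex $v$ of type $0$ and an apartment in its link whose chambers reduce modulo $q$ into distinct $\bG(\bar k_q[t])$-orbits.
\end{lemma}

\begin{proof}
Choose $\mu\in X_*(\bT)$ such that all chambers of $\mathcal A_0$ containing $\mu$ lie in $\mathcal S_0$. By Soul\'e's theorem, their copies in $X_{\bar k_q}$ lie in distinct orbits. Write $t^\mu=l_1\cdots l_k\beta$, where each $l_i$ lies in one of the groups $\bL_{\pi_j}(\OO_q)$ and $\beta$ fixes $c_0$.

The tuples $(l'_i)$ for which $h(l_1'\cdots l_k'x_0)=0$ form a Zariski open set, which contains $(1,\dots,1)$. By unirationality, the $\OO_q$-points congruent to $(l_i)$ modulo $q$ are Zariski dense. So we can choose such a point in the open set. Put $y=l_1'\cdots l_k'\beta$. Then $v=yx_0$ is generic and $\bar y=t^\mu$. The required apartment is the image under $y$ of the standard apartment in the link of $x_0$.
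\end{proof}

\begin{proof}[Proof of Proposition \ref{cycles}]
Take $v$ from Lemma \ref{apartment}, write $v=gx_0$ with $g\in\bG(K[t])$, and let $a$ be the divisor of defects of $v$. Let $\Sigma$ consist of $q$ and the primes at which $g$ is not integral. Let $p\notin\Sigma$, so that $a_p=0$.

Choose $u\in\bU^-_{\pi_0}(K)$ which is integral at every prime except $p$, is not integral at $p$, and is so close to $1$ at the primes of $\Sigma$ that $\gamma=gug^{-1}$ is integral there. Put $v_p=\gamma v=gux_0$. Since $\gamma$ is integral away from $p$, we have $\delta_{p'}(v_p)=a_{p'}$ for all $p'\neq p$. The only root of $\bU^-_{\pi_0}$ is the highest root, which takes the value $1$ on $\pi_0$. Thus $u|_{t=0}=1$, and Lemma \ref{cocompact} gives $\delta_p(v_p)=\delta_p(ux_0)>0$. So the vertices $v_p$ lie outside $Z_a$ and in distinct $\Gamma$-orbits.

The chamber $guc_0$ contains $v_p$ and has the same $0$-panel as $gc_0$. Hence $\delta_p^1(guc_0)=0$. For almost all $p$, Lemma \ref{local} now gives an apartment in the link of $v_p$ on which $\delta_p^1=0$. The $\gamma$-translate of the apartment in Lemma \ref{apartment} is another apartment in this link, and its chambers reduce modulo $q$ into distinct orbits. These two properties are open in the $p$-adic and $q$-adic topologies, respectively. Pairs of opposite chambers form a smooth rational variety, so weak approximation gives one apartment with both properties.

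Let $B_p$ be the cone from $v_p$ on the fundamental cycle of this apartment. Its chambers belong to $C_1(a)$. So its boundary, which consists of their $0$-panels, lies in $Z_a$ by Lemma \ref{panels}. Its chambers have coefficients $\pm1$, are not in $Z_a$, and lie in distinct $\Gamma$-orbits. Different primes $p$ give disjoint sets of orbits, and the proposition follows.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is vacuous if $r=1$, so suppose that $r\geq2$. We use Brown's criterion \cite{Brown87} in the following form. Suppose that a group acts on a complex with cell stabilizers of type $F_\infty$, and that the complex is a directed union of cocompact invariant subcomplexes. If for each of these subcomplexes, all of its spheres of dimension less than $m$ are null-homotopic in a single larger one, then the group is of type $F_m$. By Lemmas \ref{stab} and \ref{cocompact} and Proposition \ref{connected}, this applies to $\Gamma$ acting on $\bigcup_aZ_a$, with $m=r-1$.

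For (2), let $r\geq1$ and take $a$ from Proposition \ref{cycles}. All homology has coefficients in $\FF$. Since $\dim X=r$, there are natural maps
\[
H_r(X,Z_a)\longrightarrow H_r^\Gamma(X,Z_a)\longrightarrow H_r\big(C_*(X,Z_a)_\Gamma\big)\subset C_r(X,Z_a)_\Gamma .
\]
The composite has infinite dimensional image by Proposition \ref{cycles}, so $H_r^\Gamma(X,Z_a)$ is infinite dimensional. On the other hand, consider the equivariant homology spectral sequence \cite[VII.7]{Brown82}
\[
E^1_{i,j}=\bigoplus_{\sigma}H_j(\Gamma_\sigma)\ \Longrightarrow\ H^\Gamma_{i+j}(Z_a),
\]
where $\sigma$ runs over the orbits of $i$-cells of $Z_a$. Its terms are finite dimensional by Lemmas \ref{stab} and \ref{cocompact}. So $H^\Gamma_{r-1}(Z_a)$ is finite dimensional. Because $X$ is contractible, we have an exact sequence
\[
H_r(\Gamma)\longrightarrow H_r^\Gamma(X,Z_a)\longrightarrow H_{r-1}^\Gamma(Z_a).
\]
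Therefore $H_r(\Gamma;\FF)$ is infinite dimensional, and so is its dual $H^r(\Gamma;\FF)$. In particular, $\Gamma$ is not of type $FP_r$.
\end{proof}

\end{document}
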